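\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\innp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\BL}{BL}
\DeclareMathOperator{\Prox}{Prox}

\title{Brascamp--Lieb Constants in Polynomially Many Arithmetic Operations: A Proximal Method with a Logarithmic Geometric Penalty}
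\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes any finite Brascamp--Lieb constant to relative accuracy $\eps$ with a number of arithmetic operations polynomial in the bit length of the input and in $\log(1/\eps)$. Earlier bounds were polynomial in $1/\eps$, in the common denominator of the exponents, or in the distance to an approximate minimizer, and each of these can be exponentially large. This settles the question of efficiently computing these constants in the unit-cost arithmetic model. The algorithm solves the geodesically convex scaling problem of any quiver representation, including operator scaling with arbitrary prescribed marginals.

The method combines proximal steps with long geodesic steps whose directions are obtained from a Riccati equation. In dimension $N$, each round reduces a bound on the gradient norm by a factor $1-\Omega(N^{-6})$, independently of the data. The distance to an approximate minimizer enters the operation count only through its logarithm, while black-box methods on negatively curved spaces must depend on it polynomially.
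\end{abstract}

\section{Introduction}

A function on a Riemannian manifold is geodesically convex (g-convex) if it is convex along every geodesic. Much of the algorithmic interest in this notion comes from operator scaling \cite{AGLOW18} and from the Brascamp--Lieb inequalities \cite{BCCT08,GGOW18}. Given surjective linear maps $B_j:\R^n\to\R^{n_j}$ and exponents $p_j>0$, for $j=1,\dots,m$, the Brascamp--Lieb constant $\BL(B,p)\in(0,\infty]$ is the best constant in
\[
\int_{\R^n}\prod_{j} f_j(B_jx)^{p_j}\,dx\le \BL(B,p)\prod_j\Big(\int_{\R^{n_j}}f_j\Big)^{p_j},\qquad f_j\ge0 .
\]
The inequalities of H\"older, Young and Loomis--Whitney are special cases. Computing $\BL(B,p)$ is a g-convex problem over positive definite matrices.

General methods for such problems pay a \emph{geometric penalty}, which is a power of $\zeta\approx1+R\sqrt{|\kappa_{\min}|}$. Here $R$ is the distance to a minimizer and $\kappa_{\min}$ is a lower bound on the curvature. Mart\'inez-Rubio and Pokutta \cite{MP23}, who list both problems above among their applications, obtained accelerated rates with such a penalty and asked how far it can be reduced. For black-box methods a polynomial dependence on $\zeta$ is unavoidable \cite{HM21,CB22,CB23}. In Euclidean space, by contrast, the ellipsoid method pays only $\log R$. The lower bounds do not cover algorithms that use the structure of the objective, which leaves the following question.

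\begin{center}
\textit{Can the g-convex problems that motivate the theory be solved to high accuracy\\ without a polynomial geometric penalty?}
\end{center}

For Brascamp--Lieb constants there is a well-known concrete form of the question. Let $b$ be the bit length of $B$ and let $D$ be the common denominator of $p$. Garg, Gurvits, Oliveira and Wigderson \cite{GGOW18} approximate $\BL(B,p)$ in time $\poly(b,D,1/\eps)$. The goal stated in \cite{VY18} and \cite[Section 5.2.4]{BKRVV23} is $\poly(b,\log D,\log(1/\eps))$. To our knowledge, this had not been reached for general data even when arithmetic operations have unit cost.

\paragraph{Main results}
We approximate $\log\BL(B,p)$ to additive error $\eps$, and find nearly optimal Gaussians, with
\[
\poly\big(n,\ m,\ \log b,\ \log D,\ \log(1/\eps)\big)
\]
arithmetic operations and comparisons, cf.\ Corollary~\ref{cor:BL}. We also solve operator scaling with arbitrary prescribed marginals at a cost polynomial in $\log(1/\eps)$, cf.\ Corollary~\ref{cor:marg}. Table~\ref{tab} compares these bounds with earlier ones. Both results follow from one scheme.

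\emph{A long-step proximal method.} For the scaling problem of any quiver representation of total dimension $N$, Algorithm~\ref{alg} reaches gradient norm $\eps$ in $O(N^6\log(1/\eps))$ rounds whenever the objective is bounded below, cf.\ Theorem~\ref{thm:main}. We assume neither strong g-convexity nor the existence of a minimizer. The geometry affects only the number of Newton iterations inside a round, by a factor that is logarithmic in $R$.

The difference between $R$ and $\log R$ is essential: for some Brascamp--Lieb data, all accurate solutions lie at distance $2^{\Omega(n)}$, cf.\ Proposition~\ref{prop:far}. These solutions have exponential bit length, so no algorithm can write them in binary in polynomial time. This is why we count arithmetic operations. Our algorithm represents the solution by an arithmetic circuit of polynomial size. On a Turing machine, it computes the constant in polynomial time \emph{given an oracle for the sign of such circuits}. We do not claim polynomial time without that oracle.

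\begin{table}[h]
\centering\small
\caption{Guarantees for Brascamp--Lieb (BL) and related problems. The last column lists the parameters, other than the accuracy, that can be exponential in the input size.}\label{tab}
\begin{tabular}{llll}
\toprule
\textbf{Method}&\textbf{Problems}&\textbf{Accuracy}&\textbf{Other dependence}\\
\midrule
\cite{GGOW18}&BL&$\poly(1/\eps)$&$\poly(D)$\\
\cite{AGLOW18} with \cite{GGOW18}&BL&$\poly\log(1/\eps)$&$\poly(D)$\\
\cite{Fra18,BFGOWW18}&prescribed marginals&$\poly(1/\eps)$&\\
\cite{SV19}&BL with all $n_j=1$&$\poly\log(1/\eps)$&$\poly\log D$\\
\cite{MP23}&smooth g-convex&$\eps^{-1/2}$&$\poly(R)$\\
\cite{HNW23}&norm minimization&$\poly\log(1/\eps)$&$\poly(R)$\\
\midrule
\textbf{Theorem \ref{thm:main}}&BL, marginals, quivers&$\poly\log(1/\eps)$&$\poly\log D\cdot\log R$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Preliminaries}

Fix an orthogonal decomposition of $\R^N$ or $\C^N$, $N\ge2$, into coordinate subspaces $V_1,\dots,V_r$, called vertices. Let $\fg$ be the space of block-diagonal matrices, and let $G$, $\fh$ and $\M$ consist of its invertible, Hermitian and positive definite elements, respectively. With the affine-invariant metric, $\M$ is a Hadamard manifold. Its geodesics are $s\mapsto g^*e^{sY}g$, with $g\in G$ and $Y\in\fh$, and their speed is the Frobenius norm $\norm Y$.

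\begin{definition}[Scaling problem]
An \emph{instance} $(A,\theta)$ consists of $N\times N$ matrices $A=(A_1,\dots,A_m)$, called arrows, and a matrix $\theta=\bigoplus_v\theta_vI_{V_v}$ with real weights $\theta_v$. Each $A_a$ is supported on one prescribed block, so it maps one vertex to one vertex. The objective is
\[
F_A(X)=\sum_a\tr(XA_aX^{-1}A_a^*)+\sum_v\theta_v\log\det X_v,\qquad X\in\M .
\]
\end{definition}

The tuple $A$ is known as a quiver representation. The group $G$ acts by $g\cdot A=(gA_ag^{-1})_a$, and $F_A(g^*Xg)-F_{g\cdot A}(X)$ does not depend on $X$. Hence we can always move the current point to $I$.

Given $Y\in\fh$, take an orthonormal eigenbasis in each vertex, with eigenvalues $y_i$, and put $w_{ij}=\sum_a|(A_a)_{ij}|^2$ in this basis. Then
\begin{equation}\label{eq:flat}
F_A(e^Y)=\sum_{i,j}w_{ij}e^{y_i-y_j}+\tr(\theta Y).
\end{equation}
So $F_A$ is g-convex, and its gradient and Hessian at $I$ are
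\[
\mu(A)=\theta+\sum_a(A_aA_a^*-A_a^*A_a)\in\fh,\qquad E_A(Y)=\sum_a\norm{[Y,A_a]}^2=\sum_{i,j}w_{ij}(y_i-y_j)^2 .
\]
The gradient of $F_A$ at $g^*g$ has norm $\norm{\mu(g\cdot A)}$.

A \emph{projection} always means an orthogonal projection $P\in\fh$, and we write $Q=I-P$. Its image is a \emph{graded} subspace $U=\bigoplus_vU_v$, with $U_v\subseteq V_v$. The \emph{weight} of $U$ is $\tr(\theta P)=\sum_v\theta_v\dim U_v$, and $U$ is \emph{invariant} if $QA_aP=0$ for all $a$.

\begin{definition}[Feasibility]
Let $\delta(A)\in[0,\infty]$ be the minimum of $(\sum_a\norm{QA_aP}^2)^{1/2}$ over the projections with $\tr(\theta P)>0$, and let $\chi(A)=\max\{16,1/\delta(A)\}$. The instance is \emph{feasible} if $\tr\theta=0$ and $\delta(A)>0$.
\end{definition}

By compactness, $\delta(A)>0$ means that no invariant graded subspace has positive weight, so feasibility is King's semistability condition \cite{Kin94}. If $F_A$ is bounded below, then the instance is feasible: take $Y=\pm sI$ and $Y=-sP$ in \eqref{eq:flat} and let $s\to\infty$.

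\subsection{Notation}

We use $\innp{X,Y}=\operatorname{Re}\tr(X^*Y)$ and its norm $\norm\cdot$. For tuples, inner products are summed over $a$, multiplication by a matrix is componentwise, and $[Z,W^*]$ stands for $\sum_a[Z_a,W_a^*]$. All tuples have the same block supports as $A$. With these conventions,
\begin{equation}\label{eq:cut}
\innp{\mu(A),P}=\tr(\theta P)+\norm{PAQ}^2-\norm{QAP}^2 .
\end{equation}
We let $\cond(g)=\max\{1,\norm g_{\rm op}\}\max\{1,\norm{g^{-1}}_{\rm op}\}$, which is submultiplicative. The number $\delta(A)$ is the distance from $A$ to the set of tuples that have an invariant graded subspace of positive weight. That set is $G$-invariant, so
\begin{equation}\label{eq:delta}
\delta(A)/\cond(g)\le\delta(g\cdot A)\le\cond(g)\,\delta(A).
\end{equation}
An \emph{operation} is an exact addition, subtraction, multiplication, division or comparison of real numbers. There is no floor function, and the only constants are $0$ and $1$. An $\eps$-minimizer is a point whose value is at most $\inf F_A+\eps$.

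\section{Algorithmic framework and convergence results}

We first describe the ideas. The algorithm measures progress by the gradient norm. Replacing $(A,\theta)$ with $(sA,s^2\theta)$ multiplies the objective by $s^2$, so we rescale after each round and always start a round with $\norm{\mu(A)}\le1$.

A round begins with a proximal step, denoted $\Prox(A)$. It returns $u\in G$ such that $u^*u$ approximately minimizes
\begin{equation}\label{eq:prox}
h(X)=F_A(X)+\tfrac12\tr(X+X^{-1}).
\end{equation}
This step has length $O(1)$ and incurs no geometric penalty. If it fails to reduce the gradient norm, then the gradient almost commutes with the arrows. Splitting its spectrum at a large gap then gives the following object. We use the parameters
\[
\kappa=\frac1{4N\lceil\sqrt N\rceil},\qquad\beta=\frac\kappa{60},\qquad\gamma=\Big(\frac{\beta\kappa}6\Big)^2=\Theta(N^{-6}).
\]

\begin{definition}[Cut]
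A projection $P\ne0,I$ is a \emph{cut} of $A$ if $\norm{PAQ}^2+\norm{QAP}^2\le\beta^2$ and $x^*\mu(A)x-y^*\mu(A)y\ge\kappa$ for all unit vectors $x\in\im P$ and $y\in\im Q$.
\end{definition}

Given a cut, we split $A$ into its diagonal, incoming and outgoing parts,
\[
\bar A=PAP+QAQ,\qquad S=PAQ,\qquad C=QAP .
\]
The element $P+tQ$ multiplies $C$ by $t$. As in a network flow, enlarging $C$ moves excess from $\im P$, where the gradient is high, to $\im Q$, where it is low. This is how Linial, Samorodnitsky and Wigderson scale nonnegative matrices \cite{LSW00}.

For subspaces the argument fails. Rotating $\im P$ slightly changes $C$, so most of $C$ may be caused by a small error in the choice of subspace. Enlarging that part of $C$ makes no progress. The remaining part can be doubly exponentially small, so we have to isolate it to very high precision.

We do this by replacing $\im P$ with the graph of a map $\xi\in Q\fg P$. Since $\xi^2=0$,
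\begin{equation}\label{eq:ric}
(I-\xi)\cdot A=\bar A+S+S\xi-\xi S+\Psi(\xi),\qquad\Psi(\xi)=C+\partial\xi-\xi S\xi,\qquad\partial\xi=\bar A\xi-\xi\bar A .
\end{equation}
Let $\partial^+$ be the pseudoinverse of the linear map $\partial$ on $Q\fg P$, and let $\Pi=\partial\partial^+$ be the orthogonal projection onto its image. We solve the Riccati equation $\partial^+\Psi(\xi)=0$ and then enlarge $\Psi(\xi)$. Two facts make this work. First, the spectral gap of the gradient bounds the smallest singular value of $\partial$ from below, so Newton's method converges quadratically from $\xi=0$. A step of length $\ell$ then needs only about $\log\ell$ iterations. Second, an outgoing part orthogonal to $\im\partial$ creates no off-diagonal gradient, so the flow argument becomes valid. A second proximal step absorbs the errors caused by $S$.

\begin{algorithm}[h]
\caption{Long-step proximal method}\label{alg}
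\begin{algorithmic}[1]
\Require A feasible instance $(A,\theta)$ with $\norm{\mu(A)}\le1$, and a number of rounds $T$.
\Statex To \emph{apply} $u\in G$ means to set $A\gets u\cdot A$ and $g\gets ug$.
\State $g\gets I$
\For{$k=1$ \textbf{to} $T$}
\State Apply $\Prox(A)$\label{l:prox1}\Comment{Lemma \ref{lem:prox}}
\If{$\norm{\mu(A)}>1-2\gamma$}
\State Find a cut $P$ of $A$
\State Run Newton's method on $\partial^+\Psi(\xi)=0$ from $\xi=0$, until $\norm{\Pi\Psi(\xi)}\le\beta\norm{\Psi(\xi)}$\label{l:newton}
\State Find a power $t$ of $5/4$ with $\kappa/3\le t^2\norm{\Psi(\xi)}^2\le2\kappa/3$
\State Apply $(P+tQ)(I-\xi)$\label{l:long}\Comment{Long step}
\State Apply $\Prox(A)$\label{l:prox2}
\EndIf
\State $A\gets A/(1-\gamma)$;\quad $\theta\gets\theta/(1-\gamma)^2$\label{l:rescale}
\EndFor
\State \Return $g$
\end{algorithmic}
\end{algorithm}

We now state the guarantees. The proofs are in the appendices. The main step concerns a single round.

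\begin{proposition}\label{prop:round}
Suppose that a round of Algorithm~\ref{alg} starts with a feasible instance satisfying $\norm{\mu(A)}\le1$. Then all its steps are well defined, and it ends with such an instance. In terms of the tuple $A$ at its start, the round takes $\poly(N,m,\log(2+\norm A))\log\log\chi(A)$ operations, increases $2+\norm A$ by at most a constant factor, and applies in total an element $u$ with $\cond(u)=O(\chi(A))$.
\end{proposition}

\begin{theorem}\label{thm:main}
Let $(A,\theta)$ be feasible, with $\norm A,\norm\theta\le1/2$, and let $\eps\in(0,1/2)$. Running $T$ rounds of Algorithm~\ref{alg} takes $\poly(N,m,T)\log\log\chi(A)$ operations, and the output $g$ has the following properties.
\begin{enumerate}
\item For a suitable $T=O(N^6\log(1/\eps))$, we have $\norm{\mu(g\cdot A)}\le\eps$.
\item Let $D$ be a positive integer such that $D\theta$ is integral. For a suitable $T=O(N^6\log(ND/\eps))$, the point $g^*g$ is an $\eps$-minimizer of $F_A$. Its value can be computed to additive error $\eps$ within the same bound on the operations.
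\end{enumerate}
In the setting of the second statement, $\log\log\chi(A)=O(\log(2+R+\log D))$, where $R$ is the distance from $I$ to any $\frac1{2D}$-minimizer. If $A$ is rational with bit length $b$, then $\log\log\chi(A)=O(N^2+\log b)$ for every feasible $\theta$.
\end{theorem}

Any instance can be normalized as in the theorem by passing to $(sA,s^2\theta)$. If the arrows form no directed cycle, as in the next two corollaries, then $A$ can also be shrunk by an element of $G$, which does not affect the accuracy.

\begin{corollary}[Brascamp--Lieb constants]\label{cor:BL}
Let $B$ be rational with bit length $b$, and let $p$ have common denominator $D$. With $\poly(n,m,\log b,\log D,\log(1/\eps))$ operations, a deterministic algorithm either correctly reports that $\BL(B,p)=\infty$, or computes $\log\BL(B,p)$ to additive error $\eps$ together with Gaussians that attain the constant up to a factor $e^\eps$.
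\end{corollary}

PosSLP is the problem of deciding whether the integer computed by a circuit over $\{1,+,-,\times\}$ is positive. On rational inputs, polynomially many operations can be simulated in polynomial time with a PosSLP oracle \cite{ABKM09}. This gives the statement about Turing machines made in the introduction.

\begin{corollary}[Prescribed marginals]\label{cor:marg}
Let $W_1,\dots,W_m\in\C^{n'\times n}$ have rational real and imaginary parts of total bit length $b$. Let $p\in\R^n$ and $q\in\R^{n'}$ be nonincreasing probability vectors. Call a pair of invertible matrices $(g_1,g_2)$ an $\eps$-scaling if, for $W_a'=g_2W_ag_1^{-1}$, the ordered spectra of $\sum_a(W_a')^*W_a'$ and $\sum_aW_a'(W_a')^*$ are within Euclidean distance $\eps$ of $p$ and $q$. If $\eps$-scalings exist for all $\eps>0$, then a randomized algorithm finds one with probability at least $2/3$, using $\poly(n,n',m,\log b,\log(1/\eps))$ operations.
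\end{corollary}

For uniform marginals, Theorem~\ref{thm:main} applies directly with two vertices and no randomness is needed. Our last statement shows that bounds polynomial in $R$ cannot give Corollary~\ref{cor:BL}.

\begin{proposition}\label{prop:far}
For every $s\ge1$ there is a Brascamp--Lieb datum with finite constant, entries in $\{0,1,2\}$ and $n,m,\log D=O(s)$, such that every $\frac1{2D}$-minimizer $X$ of its objective \eqref{eq:BLobj} has condition number at least $2^{2^{s+1}}/(4D)$. In particular, $\dist(I,X)=\Omega(2^s)$ as $s\to\infty$, and if $X$ is rational, it has bit length $2^{\Omega(s)}$.
\end{proposition}

\section{Related work and comparisons}

The algorithm of \cite{GGOW18} reduces the Brascamp--Lieb problem to operator scaling in a dimension proportional to $D$. Using the second-order method of \cite{AGLOW18} after this reduction improves the dependence on $\eps$, but not on $D$. Vishnoi and Yildiz \cite{VY18} gave g-convex formulations of polynomial dimension, and Weber and Sra \cite{WS22} analyzed a fixed-point iteration in the Thompson metric. When all $n_j=1$, the problem is convex in the Euclidean sense and was solved by Straszak and Vishnoi \cite{SV19}. For quivers, \cite{IOS24} decides semistability in time polynomial in the magnitude of the weights. Hirai \cite{Hir26} tests approximate membership in the Brascamp--Lieb polytope without dependence on $D$. The first-order methods of \cite{Fra18,BFGOWW18,DSW26} depend polynomially on $1/\eps$.

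\paragraph{High-accuracy methods.}
The second-order method of \cite{BFGOWW19} and the interior-point method of \cite{HNW23} handle more general group actions than we do. Their bounds are polynomial in the distance to an approximate minimizer. Franks and Reichenbach \cite{FR21} showed that this distance can be exponential for tensor scaling. Proposition~\ref{prop:far} exhibits the same obstacle in our setting.

\paragraph{Lower bounds.}
The oracle lower bounds of \cite{HM21,CB22,CB23} have recently been sharpened in hyperbolic space \cite{Cri26,WZZ26}, and negative curvature also rules out good barriers for interior-point methods \cite{CNW26}. Theorem~\ref{thm:main} is consistent with these results because the Riccati equation uses the arrows themselves, and not only values and gradients of $F_A$.

\paragraph{Sources of the techniques.}
The closest algorithmic ancestor is \cite{LSW00}. We take from it the idea of splitting the marginals at a large gap and scaling one side until the Euclidean error drops by an inverse polynomial fraction. This idea was extended to frames, which correspond to $n_j=1$, in \cite{DTK23,DR24}. There the two sides are subsets of a finite set, and no correction of a subspace is needed. Those algorithms are strongly polynomial, while we keep a factor $\log b$.

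Refining invariant subspaces through Riccati equations is classical \cite{Ste73}. Identity \eqref{eq:weitz} is standard in the study of moment maps \cite{Kir84,Nes84}. Inexact Riemannian proximal steps were used to control geometric penalties in \cite{MP23}, and we implement ours with the trust-region Newton scheme of \cite{CMTV17,AGLOW18}. Lemma~\ref{lem:value} is a truncation argument in the spirit of \cite{SV19}, and the use of random flags for prescribed marginals comes from \cite{Fra18,BFGOWW18}. What is new is the long step and its analysis: a stalled proximal step supplies both a starting point and a conditioning bound for Newton's method, and the Newton solution yields a fixed relative decrease of the gradient.

\section{Conclusion and future directions}

For quiver scaling problems, the geometric penalty can be reduced from polynomial to logarithmic. As a result, Brascamp--Lieb constants and scalings with prescribed marginals can be computed to high accuracy with polynomially many arithmetic operations. We have not tried to optimize the exponents. It would be interesting to remove the factor $\log\log\chi(A)$ from the first statement of Theorem~\ref{thm:main}. The main remaining question is whether a similar result holds for tensor scaling. Our proof uses that the exponents in \eqref{eq:flat} are differences of two eigenvalues, so that a single subspace suffices to make progress. For tensors, a whole flag may be needed.

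\appendix

\section{Convergence of the long-step proximal method (Algorithm \ref{alg})}

We first prove Proposition~\ref{prop:round} from two lemmas, one for each kind of step. They are stated and proved right after it.

\begin{proof}[Proof of Proposition~\ref{prop:round}]
Feasibility is preserved by \eqref{eq:delta}. Since $1-2\gamma\le(1-\gamma)^2$, it suffices to show that $\norm{\mu(A)}\le1-2\gamma$ on reaching Line~\ref{l:rescale}. Suppose this does not hold after Line~\ref{l:prox1}, and write $\mu=\mu(A)$ at that moment. Lemma~\ref{lem:prox}, with $z=0$ and $\nu=1$, gives
\[
1-2\gamma<\norm\mu\le1+\gamma,\qquad E_A(\mu)\le111\gamma .
\]
As $\tr\mu=0$, the extreme eigenvalues of $\mu$ differ by at least $\norm\mu/\sqrt N$. So two consecutive eigenvalues differ by at least $\frac34N^{-3/2}\ge3\kappa$. Let $P_0$ be the spectral projection above any gap of size at least $2\kappa$. Comparing the sums that define $E_A(P_0)$ and $E_A(\mu)$ term by term, we get
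\[
\norm{P_0A(I-P_0)}^2+\norm{(I-P_0)AP_0}^2=E_A(P_0)\le\frac{111\gamma}{4\kappa^2}<0.8\beta^2 .
\]
Both conditions for a cut hold with slack, so every projection within distance $1/\poly(N,2+\norm A)$ of $P_0$ is a cut. To find one, diagonalize the blocks of $\mu$ approximately, for instance by Jacobi's method, which takes $\poly(N,\log(1/\eta))$ operations for error $\eta$. Then take the exact orthogonal projection onto the span of the computed eigenvectors above the largest gap.

By Lemma~\ref{lem:long}, after Line~\ref{l:long} the hypothesis of Lemma~\ref{lem:prox} holds with $z=2\beta$ and $\nu=1+\gamma+2\beta^2-\kappa^2/6\in[1/2,1]$. Hence, after Line~\ref{l:prox2},
\[
\norm{\mu(A)}\le\nu+448\beta^2+\gamma=1+2\gamma-\kappa^2/24\le1-2\gamma .
\]
Each proximal step has $\cond(u)\le20$, so it changes $\norm A$ and $\delta(A)$ by a factor of at most $20$. The remaining claims now follow from the bounds in the two lemmas.
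\end{proof}

The first lemma does not require the gradient of $A$ to be small. It only requires $A$ to be close to a tuple with a small gradient. This matters because $\norm A$ can be very large after rescaling, so a small perturbation of $A$ can change $\mu(A)$ a great deal.

\begin{lemma}[Proximal step]\label{lem:prox}
Suppose that $\norm{A-\hat A}\le z\le1/10$ and $\norm{\mu(\hat A)}\le\nu$ for some tuple $\hat A$ and some $\nu\in[1/2,1]$. Given $(A,\theta)$, we can compute $u=\Prox(A)\in G$ with $\poly(N,m,\log(2+\norm A))$ operations, such that $\cond(u)\le20$ and $A'=u\cdot A$ satisfies
\[
\norm{\mu(A')}\le\nu+112z^2+\gamma .
\]
If $\norm{\mu(A)}\le1$, then also $E_{A'}(\mu(A'))\le55(1-\norm{\mu(A')})+\gamma$.
\end{lemma}

\begin{proof}
For $Y\in\fh$ we have $\innp{\mu(A)-\theta,Y}=\innp{[Y,A],A}$, and the map $[Y,\cdot]$ is self-adjoint with norm at most $2\norm Y$. Expanding this quadratic form around $A$ gives
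\begin{equation}\label{eq:pert}
|\innp{\mu(A),Y}|\le(\nu+2z^2)\norm Y+2z\sqrt{E_A(Y)} .
\end{equation}

\emph{Localization.} Let $\norm Y=3$, so that $|y_i-y_j|\le3\sqrt2$. In this range $e^x\ge1+x+x^2/6$. Using \eqref{eq:flat}, \eqref{eq:pert} and $\cosh y\ge1+y^2/2$, we get
\[
h(e^Y)-h(I)\ge\innp{\mu(A),Y}+\tfrac16E_A(Y)+\tfrac92\ge\tfrac92-3-12z^2>1 .
\]
By g-convexity, the set $\mathcal S=\{h\le h(I)+1\}$ lies in the ball of radius $3$ around $I$. So $h$ has a minimizer $e^{-K}$ with $\norm K\le3$.

\emph{The exact step.} Let $A^+=e^{-K/2}\cdot A$ and $H=\mu(A^+)$. The optimality condition for \eqref{eq:prox} is $H=\sinh K$. Work in an eigenbasis of $K$, with eigenvalues $k_i$. The coefficients in \eqref{eq:flat} for $A^+$ are $w^+_{ij}=w_{ij}e^{-(k_i-k_j)}$, and
\[
\innp{\mu(A)-H,H}=\sum_{i,j}(w_{ij}-w^+_{ij})(\sinh k_i-\sinh k_j).
\]
Every summand is nonnegative. Since $|e^x-1|\ge|x|/5$ for $|x|\le3\sqrt2$, we have $|w_{ij}-w_{ij}^+|\ge\max\{w_{ij},w^+_{ij}\}|k_i-k_j|/5$. Since $\cosh3<11$, we have $|k_i-k_j|\ge|\sinh k_i-\sinh k_j|/11$. Therefore
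\begin{equation}\label{eq:firm}
\norm H^2+\tfrac1{55}\max\{E_A(H),E_{A^+}(H)\}\le\innp{\mu(A),H}.
\end{equation}
Combining this with \eqref{eq:pert} and $2z\sqrt E\le E/55+55z^2$ yields $\norm H^2\le(\nu+2z^2)\norm H+55z^2$. If $\norm H\ge1/2$, dividing by $\norm H$ gives $\norm H\le\nu+112z^2$, and otherwise this bound is trivial. If $\norm{\mu(A)}\le1$, then \eqref{eq:firm} gives $\norm H\le1$ and $E_{A^+}(H)\le55\norm H(1-\norm H)\le55(1-\norm H)$. So $A^+$ satisfies both claims without the terms $\gamma$.

\emph{Required accuracy.} Suppose $\dist(u^*u,e^{-K})\le\eta\le1$. Then $\dist(I,u^*u)\le4$, so $\cond(u)\le e^{2\sqrt2}<20$. By the polar decomposition, $u=Oe^{Y/2}e^{-K/2}$ with $O\in G$ unitary and $\norm Y\le\eta$. Hence $u\cdot A$ is within distance $O(\eta\norm A)$ of a unitary conjugate of $A^+$. The quantities $\norm{\mu(A)}$ and $E_A(\mu(A))$ are invariant under such conjugation. They are also $\poly(2+\norm A)$-Lipschitz in the relevant region, because $\norm\theta\le1+2\norm{\hat A}^2$. So $\eta=\gamma/\poly(2+\norm A)$ suffices.

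\emph{Computation.} At a point $u^*u\in\mathcal S$, let $\ell(Y)$ and $q(Y)$ be the first and second derivatives of $s\mapsto h(u^*e^{sY}u)$ at $0$. This function of $s$ is an affine function plus a nonnegative combination of exponentials $e^{s\omega}$ with $|\omega|\le2\norm Y$. Since $x^2/3\le e^x-1-x\le x^2$ for $|x|\le1$,
\[
\ell(Y)+\tfrac13q(Y)\le h(u^*e^Yu)-h(u^*u)\le\ell(Y)+q(Y)\qquad\text{for }\norm Y\le\tfrac12 .
\]
Let $Y$ minimize the left-hand side over this ball, and let $\Delta=h(u^*u)-\min h$. The minimizer of $h$ is at distance at most $6$. Moving one twelfth of the way towards it shows that $\ell(Y)+q(Y)/3\le-\Delta/12$. By the upper bound, the step $Y/3$, that is, $u\gets e^{Y/6}u$, decreases $h$ by at least $\Delta/36$.

The regularizer gives $q(Y)\ge\norm Y^2$, so $h$ is $1$-strongly g-convex and a gap of $\eta^2/2$ suffices. We start from $u=I$, where $\Delta\le3\norm{\mu(A)}$, and allow an additive error $\eta^2/100$ in each step. The accumulated error is at most $0.36\eta^2$. Thus the iterates stay in $\mathcal S$, and $O(\log((2+\norm A)/\eta))$ steps suffice. A step minimizes a strongly convex quadratic over a Euclidean ball, by bisection on the multiplier, and truncates an exponential series. The data of these tasks are bounded by $\poly(N,2+\norm A)$, so a step takes $\poly(N,m,\log((2+\norm A)/\eta))$ operations.
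\end{proof}

\begin{lemma}[Long step]\label{lem:long}
Let $(A,\theta)$ be feasible with $\norm{\mu(A)}\le1+\gamma$, and let $P$ be a cut. Then Lines~\ref{l:newton}--\ref{l:long} are well defined and take $\poly(N,m,\log(2+\norm A))\log\log\chi(A)$ operations. The element $u=(P+tQ)(I-\xi)$ satisfies $\cond(u)\le4\chi(A)$ and $\norm{u\cdot A}\le\norm A+1$, and there is a tuple $\hat A$ with
\[
\norm{u\cdot A-\hat A}\le2\beta,\qquad\norm{\mu(\hat A)}\le1+\gamma+2\beta^2-\kappa^2/6 .
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu(A)$. For a matrix or tuple $Z=QZP$, the positive semidefinite matrices $\sum_aZ_aZ_a^*$ and $\sum_aZ_a^*Z_a$ have trace $\norm Z^2$ and are supported on $\im Q$ and $\im P$, respectively. By the definition of a cut,
\begin{equation}\label{eq:gap}
\innp{\mu,[Z,Z^*]}\le-\kappa\norm Z^2,\qquad\norm{[Z,Z^*]}\le\sqrt2\norm Z^2 .
\end{equation}

\emph{The cut has positive weight.} Let $k=\operatorname{rank}P$. Averaging the gap condition over orthonormal bases and using $\tr\mu=0$ gives $\innp{\mu,P}(\frac1k+\frac1{N-k})\ge\kappa$. By \eqref{eq:cut}, $\tr(\theta P)\ge\kappa/2-\beta^2>0$. If $\norm\xi\le1/4$, then $\cond(I-\xi)\le2$, so \eqref{eq:ric} and \eqref{eq:delta} give
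\begin{equation}\label{eq:reslow}
\norm{\Psi(\xi)}\ge\delta((I-\xi)\cdot A)\ge\delta(A)/2>0 .
\end{equation}

\emph{Conditioning.} Let $\xi\in Q\fg P$. When we expand the two squared norms below, the cross terms cancel. Since $\theta$ commutes with $\xi$, we obtain
\begin{equation}\label{eq:weitz}
\norm{[A,\xi]}^2-\norm{[A,\xi^*]}^2=-\innp{[A,A^*],[\xi,\xi^*]}=-\innp{\mu,[\xi,\xi^*]}\ge\kappa\norm\xi^2 .
\end{equation}
Moreover $[A,\xi]=\partial\xi+S\xi-\xi S$, and these three terms are mutually orthogonal. Therefore $\norm{\partial\xi}^2\ge(\kappa-2\beta^2)\norm\xi^2\ge\kappa^2\norm\xi^2$. So $\partial$ is injective and $\norm{\partial^+}_{\rm op}\le1/\kappa$.

\emph{Newton's method.} The equation is $\Phi(\xi)=0$, where
\[
\Phi(\xi)=\xi+\partial^+C-\partial^+(\xi S\xi),\qquad\norm{\partial^+C}\le\tfrac1{60},\qquad\norm{\partial^+(\xi S\xi')}\le\tfrac1{60}\norm\xi\norm{\xi'}.
\]
For $\norm\xi\le1$, the derivative $\Phi'(\xi)$ has an inverse of norm at most $2$. Let $e_j=\norm{\Phi(\xi_j)}$ for the Newton iterates $\xi_j$. Then $\norm{\xi_{j+1}-\xi_j}\le2e_j$, and $e_{j+1}\le(2e_j)^2/60\le e_j^2$ because $\Phi$ is quadratic. By induction, $e_j\le60^{-2^j}$ and $\norm{\xi_j}\le1/4$. Hence
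\[
\norm{\Pi\Psi(\xi_j)}=\norm{\partial\Phi(\xi_j)}\le2\norm A\,60^{-2^j}.
\]
By \eqref{eq:reslow}, the stopping test succeeds after $O(\log\log((2+\norm A)\chi(A)/\beta))$ iterations. Each of them is exact linear algebra in dimension $\poly(N,m)$.

From now on, $\xi$ is the last iterate and $\Psi=\Psi(\xi)$. We have $\norm{(I-\Pi)\Psi}\le\norm{C-\xi S\xi}\le2\beta$, so the stopping test gives $\norm\Psi\le3\beta$, and thus $\norm\Psi^2<\kappa/3$. As $(5/4)^2<2$, the required $t$ exists, and $1\le t\le1/\norm\Psi\le2\chi(A)$. Repeated squaring and binary search find it with $O(\log\log\chi(A))$ operations. Also $\cond(u)\le2t\le4\chi(A)$.

\emph{Progress.} Define $\hat C=t(I-\Pi)\Psi$ and $\hat A=\bar A+\hat C$. Then $\rho=\norm{\hat C}^2$ lies in $[\kappa/4,3\kappa/4]$. By \eqref{eq:ric},
\[
u\cdot A-\hat A=S/t+(S\xi-\xi S)+t\Pi\Psi,
\]
which has norm at most $\beta+\beta/2+\beta\sqrt\kappa\le2\beta$. In particular, $\norm{u\cdot A}\le\norm A+1$.

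We have $\mu(\hat A)=\mu(\bar A)+[\hat C,\hat C^*]+J+J^*$, where $J=[\hat C,\bar A^*]$ belongs to $Q\fg P$. For every $\xi'\in Q\fg P$,
\[
\innp{J,\xi'}=-\innp{\hat C,\partial\xi'}=0,
\]
so $J=0$. Next, the matrix $\bar\mu=P\mu P+Q\mu Q$ equals $\mu(\bar A)+[S,S^*]+[C,C^*]$, so $\norm{\mu(\bar A)-\bar\mu}\le2\beta^2$. Finally, by \eqref{eq:gap},
\[
\norm{\bar\mu+[\hat C,\hat C^*]}^2\le\norm\mu^2-2\kappa\rho+2\rho^2\le(1+\gamma)^2-\tfrac38\kappa^2\le\big(1+\gamma-\tfrac16\kappa^2\big)^2 .
\]
The triangle inequality gives the bound on $\norm{\mu(\hat A)}$.
\end{proof}

We now turn to the theorem. Its proof uses Lemmas~\ref{lem:value} and~\ref{lem:chi} below.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Initially $\norm{\mu(A)}\le\norm\theta+2\norm A^2\le1$, so Proposition~\ref{prop:round} applies to every round. After $k$ rounds, the stored instance is $A^{(k)}=(1-\gamma)^{-k}g_k\cdot A$ with weight $(1-\gamma)^{-2k}\theta$, and its gradient has norm at most $1$. In terms of the original weight, this says
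\[
\norm{\mu(g_k\cdot A)}\le(1-\gamma)^{2k},
\]
which proves the first statement.

The proposition also gives $\log(2+\norm{A^{(k)}})=O(k+1)$. Line~\ref{l:rescale} does not decrease $\delta$, so \eqref{eq:delta} gives $\chi(A^{(k+1)})=O(\chi(A^{(k)})^2)$. Thus $\log\log\chi(A^{(k)})\le\log\log\chi(A)+O(k)$. Summing the costs of the rounds gives the operation count.

For the second statement, let $c>0$ be a constant with $\norm{g_T\cdot A}^2\le e^{cT}$. Once $e^{-2\gamma T}\le1/(2D\sqrt N)$, we can apply Lemma~\ref{lem:value} to $g_T\cdot A$ with $L=(c+2)T$. It bounds the optimality gap by
\[
(c+2)TN^{3/2}e^{-2\gamma T}+Ne^{-2T}\le\poly(N)\,e^{-\gamma T},
\]
which is at most $\eps$ for the stated $T$. The value at $g^*g$ is $\norm{g\cdot A}^2+\sum_v\theta_v\log|\det g_v|^2$. Since $\cond(g)\le\prod_{k<T}O(\chi(A^{(k)}))$, the binary exponent of each $|\det g_v|^2$ has $O(T+\log N+\log\log\chi(A))$ bits. We find it by repeated squaring and binary search, and then evaluate the logarithm by a series. The two bounds on $\chi(A)$ follow from Lemma~\ref{lem:chi}.
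\end{proof}

\begin{lemma}[From gradients to values]\label{lem:value}
Suppose that $\tr\theta=0$, that $D\theta$ is integral, and that $\norm{\mu(A)}\le\sigma\le1/(2D\sqrt N)$. Then, for every $L\ge1$,
\[
F_A(I)-\inf F_A\le\sigma N^{3/2}L+N\norm A^2e^{-L}.
\]
\end{lemma}

\begin{proof}
Fix $Y\in\fh$ and an eigenbasis, and regard \eqref{eq:flat} as a convex function $f(y)$ of the eigenvalues. It is invariant under adding a constant to all coordinates, and $\norm{\nabla f(0)}\le\sigma$.

Suppose that two consecutive values among the $y_i$ differ by $\lambda>L$. Let $P$ project onto the coordinates below this gap. If we raise these coordinates at unit speed, the derivative of $f$ is at most
\[
\tr(\theta P)-e^\lambda\norm{QAP}^2+e^{-\lambda}\norm A^2 .
\]
The sum of the first two terms is nonpositive. Indeed, if $\tr(\theta P)>0$, then $\tr(\theta P)\ge1/D\ge2\innp{\mu(A),P}$, and \eqref{eq:cut} gives $\tr(\theta P)\le2\norm{QAP}^2$. So shrinking the gap to $L$ increases $f$ by at most $\int_L^\infty e^{-\lambda}\norm A^2d\lambda=e^{-L}\norm A^2$, and leaves the other gaps unchanged.

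After shrinking all large gaps and translating, we reach a point $y'\in[0,NL]^N$. Convexity gives $f(y')\ge f(0)-\sigma N^{3/2}L$. Since $f(y')\le f(y)+N\norm A^2e^{-L}$ and $Y$ was arbitrary, the lemma follows.
\end{proof}

The next lemma uses the following consequence of \cite[Theorem 1]{JPT13}.

\begin{fact}\label{fact:jpt}
Let a compact subset of $\R^k$ be defined by $O(k)$ polynomial equations, and let $f$ be another polynomial. Suppose that all these polynomials have degree at most $4$ and integer coefficients of at most $b$ bits. If the minimum of $f$ over the set is positive, then it is at least $2^{-b\,2^{O(k)}}$.
\end{fact}

\begin{lemma}\label{lem:chi}
Let $(A,\theta)$ be feasible.
\begin{enumerate}
\item If $D\theta$ is integral and $X$ is a $\frac1{2D}$-minimizer, then
\[
\frac1{4D\,\delta(A)^2}\le\norm X_{\rm op}\norm{X^{-1}}_{\rm op}\le e^{\sqrt2\dist(I,X)} .
\]
\item If $A$ is rational with bit length $b$, then $\log\log\chi(A)=O(N^2+\log b)$.
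\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, let $X=g^*g$ and $A'=g\cdot A$, and take a projection with $\tr(\theta P)>0$. By \eqref{eq:flat},
\[
-\tfrac1{2D}\le F_{A'}(e^{-P})-F_{A'}(I)\le(e-1)\norm{QA'P}^2-\tfrac1D .
\]
So $\delta(A')^2\ge1/(4D)$. Scalars act trivially on $A$, so we may apply \eqref{eq:delta} with $g/\norm g_{\rm op}$. This gives $\delta(A')^2\le\norm X_{\rm op}\norm{X^{-1}}_{\rm op}\delta(A)^2$, which is the left inequality. The right one follows from $\dist(I,X)=\norm{\log X}$.

For the second statement, fix the ranks of the blocks of $P$. The projections with these ranks form a compact set, defined in $O(N^2)$ real variables by $P=P^*$, $P^2=P$ and the traces of the blocks. If their weight is positive, then the quartic $\norm{(I-P)AP}^2$ has a positive minimum on this set. After clearing denominators, its coefficients have $\poly(N,b)$ bits, and Fact~\ref{fact:jpt} applies.
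\end{proof}

\section{Brascamp--Lieb constants and prescribed marginals}

\begin{proof}[Proof of Corollary~\ref{cor:BL}]
Lieb's theorem \cite{Lie90} states that
\[
\BL(B,p)^2=\sup_{Y_j\succ0}\frac{\prod_j(\det Y_j)^{p_j}}{\det\big(\sum_jp_jB_j^*Y_jB_j\big)},
\]
where the quotient is the square of the ratio attained by $f_j(x)=e^{-\pi x^*Y_jx}$. Take a vertex $V_0=\R^n$ of weight $1$, vertices $V_j=\R^{n_j}$ of weight $-p_j$, and arrows $B_j:V_0\to V_j$. Then $N\le n(m+1)$, and the objective is
\begin{equation}\label{eq:BLobj}
F(X)=\tr\Big(X_0^{-1}\sum_jB_j^*X_jB_j\Big)+\log\det X_0-\sum_jp_j\log\det X_j .
\end{equation}
The infimum of the first two terms over $X_0$ is $n+\log\det\sum_jB_j^*X_jB_j$. Substituting $X_j=p_jY_j$ yields
\[
\inf F=n-\sum_jp_jn_j\log p_j-2\log\BL(B,p),
\]
and an $\eps$-minimizer gives Gaussians that are optimal up to a factor $e^{\eps/2}$.

If $\tr\theta\ne0$, the constant is infinite. Otherwise $\sum_jp_jn_j=n$, so $\norm\theta\le2n$. Acting on $V_0$ by the scalar $2+2\norm B^2$ makes $\norm A\le1/2$. Rescaling by $s=1/(2n)$ then makes $\norm\theta\le1/2$, and multiplies $D$ and $1/\eps$ by $4n^2$. If the instance is feasible, Theorem~\ref{thm:main} gives the result.

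If it is not feasible, then the constant is infinite, and \eqref{eq:cut} shows that $\norm{\mu(g\cdot A)}\ge1/(D\sqrt N)$ for every $g$, where $D$ is the new denominator. So we run the algorithm for the number of operations that suffices in the feasible case, and report $\infty$ if it has not produced a smaller gradient.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:marg}]
Let $M$ and $M'$ be invertible matrices of sizes $n$ and $n'$. Take vertices $V=\C^n$ and $V'=\C^{n'}$ of weight $0$, joined by the arrows $W_a$. Put $p_{n+1}=q_{n'+1}=0$. For each $i\le n$, add a vertex $\C^i$ of weight $c_i=p_i-p_{i+1}$ and an arrow $L_i:\C^i\to V$ given by the first $i$ columns of $M$. For each $j\le n'$, add a vertex $\C^j$ of weight $-(q_j-q_{j+1})$ and an arrow from $V'$ to it given by the first $j$ rows of $M'$. Then $\tr\theta=0$ and $\norm\theta\le\sqrt2$, and there is no directed cycle.

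Suppose that $\norm\mu\le\sigma$ after acting by an element of $G$, and keep the same names for the transformed arrows. The images of the $L_i$ are still nested. If $P_i$ projects onto $\im L_i$, then $\sum_ic_iP_i$ has spectrum $p$. The blocks of $\mu$ at $\C^i$ and at $V$ are
\[
c_iI-L_i^*L_i\qquad\text{and}\qquad\sum_iL_iL_i^*-\sum_aW_a^*W_a .
\]
Since $\norm{L_iL_i^*-c_iP_i}=\norm{L_i^*L_i-c_iI}$, we get $\norm{\sum_aW_a^*W_a-\sum_ic_iP_i}\le(n+1)\sigma$. By the Hoffman--Wielandt inequality, the spectrum of $\sum_aW_a^*W_a$ is within $(n+1)\sigma$ of $p$. The same argument applies at $V'$. So the corollary follows from Theorem~\ref{thm:main} if we can choose $M$ and $M'$, of polynomial bit length, that make the instance feasible.

Some complex choice is feasible. Take an $\eta$-scaling, and choose $M,M'$ so that after this scaling their columns and rows, respectively, are ordered orthonormal eigenbases of the two marginals. Acting by scalars on the added vertices, we can make $\norm\mu=O(\eta)$. By \eqref{eq:cut}, every invariant graded subspace then has weight at most $\sqrt N\norm\mu$. There are finitely many possible weights, so the instance is feasible for small $\eta$. By continuity of $\delta$, the feasible pairs $(M,M')$ contain a nonempty Euclidean open set.

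Every graded subspace is the graph of a map $\xi$ over one of the $2^N$ coordinate subspaces. For each coordinate subspace of positive weight, invariance of the graph is the system $\Psi(\xi)=0$ from \eqref{eq:ric}. It has degree at most $3$ in the $O(N^2)$ variables $(\xi,M,M')$. By the B\'ezout inequality \cite{Hei83}, its solution set has degree $2^{O(N^2)}$, and so does the Zariski closure of its projection to $(M,M')$. The projection is constructible and misses a nonempty Euclidean open set, so its closure is a proper subvariety. Hence all infeasible or singular pairs lie on one hypersurface of degree $2^{O(N^2)}$. By the Schwartz--Zippel lemma, random integer entries of $O(N^2)$ bits avoid it with probability at least $2/3$.
\end{proof}

\section{Exponentially distant minimizers}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
By Lemma~\ref{lem:chi}, it suffices to find a datum whose instance is feasible and has $\delta\le2^{-2^s}$. Its constant is then finite by Theorem~\ref{thm:main}. We first encode repeated squaring in a quiver, and then convert the quiver to a Brascamp--Lieb datum.

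\emph{The quiver.} Let $V_0=V_{2s+2}=\R$, let $V_1=V_3=\dots=V_{2s+1}=\R^2$, and let $V_2=V_4=\dots=V_{2s}=\R^3$. The arrows are the following, where $1\le i\le s$:
\begin{align*}
V_0\to V_1&:\ x\mapsto(x,2x),&V_{2i}\to V_{2i-1}&:\ (x,y,z)\mapsto(x,y)\ \text{ and }\ (x,y,z)\mapsto(y,z),\\
V_{2s+1}\to V_{2s+2}&:\ (x,y)\mapsto x,&V_{2i}\to V_{2i+1}&:\ (x,y,z)\mapsto(x,z).
\end{align*}
Let $\theta_v=\pm4^{2s+2-v}$, with the plus sign exactly for $v=0,2,\dots,2s$.

Given $U_0,\dots,U_{v-1}$, invariance under the arrows between $v$ and earlier vertices bounds $U_v$ from above if $\theta_v>0$, and from below if $\theta_v<0$. Taking the extreme choice at each vertex in turn defines an invariant subspace $U^*$. If $U^*_{2i-1}=\R(1,c)$, then $U^*_{2i}=\R(1,c,c^2)$ and $U^*_{2i+1}=\R(1,c^2)$. So $U^*_{2s+1}=\R(1,2^{2^s})$ and $U^*_{2s+2}=\R$. Any other invariant graded subspace loses weight at least $|\theta_v|$ at the first vertex $v$ where it differs from $U^*$. It gains at most $3\sum_{v'>v}|\theta_{v'}|<|\theta_v|$ afterwards. Hence $U^*$ has the maximum weight, which we call $\omega\ge0$.

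Add a vertex $\R$ of weight $-\omega$, the sink, which receives every coordinate of every $V_v$ through a separate arrow. Add another vertex $\R$, the source, with an arrow to every basis vector of every $V_v$, and choose its weight so that $\tr\theta=0$. An invariant graded subspace that contains the source is the whole space. Any other nonzero one contains the sink, and so has weight at most $\omega-\omega=0$. Thus the instance is feasible.

Now change the arrow $V_{2s+1}\to V_{2s+2}$ to $(x,y)\mapsto x-2^{-2^s}y$. Replacing the last component of $U^*$ by $0$ and adding the sink then gives an invariant subspace of weight $1$.

\emph{The datum.} Let $\R^n$ be the sum of all vertices, with coordinate projections $\pi_v$. Let $m_0$ be the number of arrows, and let $d_v$ be the number of arrows entering $v$. Put $\Lambda=n\max_v|\theta_v|+1$ and $D=\Lambda(m_0n+1)$. The datum consists of each $\pi_v$, with exponent $(D-\theta_v-\Lambda d_v)/D>0$, and of a map $B_a=A_a\pi_{v(a)}+\pi_{v'(a)}$, with exponent $\Lambda/D$, for each arrow $a$ from $v(a)$ to $v'(a)$. For every subspace $U\subseteq\R^n$,
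\begin{align*}
D\Big(\dim U-\sum_jp_j\dim B_jU\Big)={}&\sum_v\theta_v\dim\pi_vU-D\Big(\sum_v\dim\pi_vU-\dim U\Big)\\
&-\Lambda\sum_a\big(\dim B_aU-\dim\pi_{v'(a)}U\big).
\end{align*}
If $U$ is not graded, the second term is at most $-D$ and the total is negative. If $U$ is graded, then $B_aU=A_aU_{v(a)}+U_{v'(a)}$. In that case the total is negative if $U$ is not invariant, and equals the weight of $U$ if it is. So the total is always nonpositive and vanishes for $U=\R^n$, which means that the instance \eqref{eq:BLobj} is feasible. After the change above, which moves one entry by $2^{-2^s}$, the total equals $1$ for some $U$. Hence $\delta\le2^{-2^s}$.
\end{proof}

\end{document}
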